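\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\pr}{\mathbb P}\newcommand{\V}{\mathbb V}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fc}{\mathfrak c}\newcommand{\sT}{\mathsf T}
\newcommand{\ind}{\mathbf 1}\newcommand{\dd}{\,\mathrm d}\newcommand{\eps}{\varepsilon}
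\newcommand{\ip}[1]{\langle #1\rangle}\newcommand{\gE}{\gamma_{\mathrm E}}

\begin{document}
\title[The first-passage metric on spread-out lattices]{The Scaling Limit of the First-Passage Metric on Spread-Out Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first-passage percolation with i.i.d.\ exponential weights on the $\ell$-spread-out lattice $\Z^d$ as $\ell\to\infty$. In every dimension and every direction, we find the scaling limit of the metric at distances of order $\ell(\log\ell)^3$, jointly for any finite set of sources and targets. For one source, the limit is the logarithm of the stochastic heat equation on $\R^{d-1}$ with multiplicative Cauchy noise, plus independent endpoint terms. Several sources, however, do not see a common noise. Their joint limit is described by a new object: a family of solutions of this equation, indexed by the head starts of the sources, whose jumps are max-linear functions of the index. We prove that this property determines the law of the family. The uniqueness proof rests on a self-duality, which is the continuum form of the symmetry of the metric.
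\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{The Model}
Fix $d\ge1$ and a norm $\|\cdot\|$ on $\R^d$. The $\ell$-spread-out lattice joins two points of $\Z^d$ when their distance is at most $\ell$. We shrink it by the factor $\ell$, so the vertex set is $\V=\ell^{-1}\Z^d$, and $v,v'$ are neighbours when $0<\|v-v'\|\le1$. Let $N\asymp\ell^d$ be the degree. The edges carry independent $\mathrm{Exp}(1)$ weights, and $T(v,v')$ is the least total weight of a path from $v$ to $v'$.

Dey and Kim \cite{DK} studied this model on the cycle. They showed that its first order is given by the speed of a branching random walk. They also proved Gaussian fluctuations at long distances, and an extreme-value limit when the range is comparable to the size of the graph. Two of their open problems \cite[Section 9, items 7 and 9]{DK} ask for the nature of the fluctuations when $d\ge2$ and for the joint limit of growth from several sources. We answer both questions at distances of order $(\log\ell)^3$ in $\V$. On this scale the interior of the geodesic contributes as much to the fluctuations as its two ends.

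We first fix a direction and the constants that go with it. Let $J$ be the uniform law on the unit ball, and let $\varphi(b)=\int e^{b\cdot v}J(\mathrm dv)$. Fix $b\in\R^d$ with $b\cdot\nabla\varphi(b)=\varphi(b)$, and put
\[
 \kappa=\varphi(b),\quad \mathsf a=\nabla\varphi(b),\quad \Sigma=\nabla^2\varphi(b),\quad \sigma^2=b\cdot\Sigma b,\quad
 \fc=\frac1{6\sigma^2}\int(b\cdot v)^3e^{b\cdot v}J(\mathrm dv).
\]
The vector $\mathsf a$ is the velocity of the front. By Legendre duality, each ray from the origin contains $\mathsf a$ for exactly one such $b$. Let $m=d-1$, and choose an $m\times d$ matrix $Q$ with $Q\Sigma b=0$ and $Q\Sigma Q^{\top}=\sigma^2I_m$.

Let $D>0$ solve the fixed-point equation
\begin{equation}\label{eq:fixed}
 D\overset{\mathrm d}=e^{-\kappa E}\bigl(D'+e^{b\cdot V}D''\bigr),
\end{equation}
where $D',D''$ are copies of $D$, $E\sim\mathrm{Exp}(1)$, $V\sim J$, and all four are independent. Up to a constant factor, $D$ is the limit of the derivative martingale of the branching random walk \cite{BK}. By Lemma~\ref{lem:wave}, there is exactly one choice of this factor for which
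\begin{equation}\label{eq:w}
 \cL(A):=\E e^{-AD},\qquad w(x):=1-\cL(e^{-x})=w_0\bigl(x+\fc+o(1)\bigr)e^{-x}\quad(x\to\infty)
\end{equation}
with some $w_0>0$. We make this choice. Define $L=L(\ell)$ as the large root of
\begin{equation}\label{eq:L}
 e^L=w_0^2\,\sigma^{-d}(\det\Sigma)^{1/2}\,c_L\,\ell^d,\qquad c_L:=\frac{L^{3(d+1)/2}}{2\pi^{d+1}}.
\end{equation}
Thus $L=d\log\ell+\frac32(d+1)\log\log\ell+O(1)$. Put
\[
 \eps_L=\frac{\sigma^2\pi^2}{2L^2},\qquad \kappa_L=\kappa-\eps_L,\qquad \gamma=\frac{\sigma^2\pi^2}{L^3}.
\]
The macroscopic position of a vertex and the centred passage time are
\begin{align*}
 \mathbf p(v)&=\Bigl(\gamma\,\frac{b\cdot v}{\kappa},\ \pi L^{-3/2}Q\Bigl(v-\frac{b\cdot v}{\kappa}\,\mathsf a\Bigr)\Bigr)\in\R\times\R^m,\\
 X(v,v')&=L+b\cdot(v'-v)-\kappa_LN\,T(v,v').
\end{align*}

\subsection{Main results}
Fix a horizon $\sT<\infty$. Let $p_t$ be the kernel of $e^{t\Delta/2}$ on $\R^m$. When $d=1$, the space $\R^m$ is a point and $p_t=1$. A \emph{Cauchy noise} is a Poisson process $\xi$ of atoms $(t,Y,\upsilon)\in(0,\sT]\times\R^m\times(0,\infty)$ with intensity $\upsilon^{-2}\dd t\dd Y\dd\upsilon$. For $s<t$, set
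\begin{equation}\label{eq:polymer}
 \cZ^\xi(s,Y;t,Y')=\lim_{\iota\downarrow0}\,(\iota e^{\gE-1})^{t-s}\sum_{n\ge0}\ \sum\ \prod_{j=1}^n\upsilon_j\prod_{j=0}^{n}p_{r_{j+1}-r_j}(y_{j+1}-y_j).
\end{equation}
Here $\gE$ is Euler's constant, $(r_0,y_0)=(s,Y)$ and $(r_{n+1},y_{n+1})=(t,Y')$. The inner sum runs over atoms $(r_j,y_j,\upsilon_j)$ with $s<r_1<\dots<r_n<t$ and all $\upsilon_j>\iota$. Set $\cZ^\xi=0$ for $t\le s$. This is the partition function of the continuum polymer of Berger and Lacoin \cite{BL}. It is the fundamental solution of
\[
 \partial_tZ=\tfrac12\Delta Z+Z\,\dot\xi,
\]
where $\dot\xi$ is the one-sided $1$-stable white noise with $\E e^{-\ip{\dot\xi,f}}=\exp\int f\log f$.

\begin{defn}[Max-linear flow]\label{def:flow}
Let $(s_i,Y_i)\in(0,\sT)\times\R^m$, $1\le i\le k$, be points, not necessarily distinct. Suppose that a filtered probability space carries the following.
\begin{enumerate}[\upshape i)]
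\item Independent copies $D_1,\dots,D_k$ of $D$. For each $s$, the family $(D_i)_{i:s_i=s}$ is $\cF_s$-measurable and independent of $\cF_{s-}$.
\item For each $\lambda\in\Q_{>0}^k$, a Cauchy noise $\xi^\lambda$ that is Poisson relative to $(\cF_t)$.
\end{enumerate}
Put
\[
 Z^\lambda(t,Y)=\sum_{i=1}^k\lambda_iD_i\,\cZ^{\xi^\lambda}(s_i,Y_i;t,Y),
\]
and let $Z^\lambda_t$ be the c\`adl\`ag version of the measure $Z^\lambda(t,Y)\dd Y$. We call $(Z^\lambda)$ a \emph{max-linear flow} with sources $(s_i,Y_i)$ if the following holds almost surely. Whenever one of the $Z^\lambda$ jumps at a time $t\notin\{s_1,\dots,s_k\}$, there are $Y\in\R^m$ and $\theta\in[0,\infty)^k$ such that
\begin{equation}\label{eq:maxlin}
 Z^\lambda_t-Z^\lambda_{t-}=\bigl(\max_i\lambda_i\theta_i\bigr)\,\delta_Y\qquad\text{for all }\lambda.
\end{equation}
\end{defn}

The definition imposes nothing else on the joint law of the noises. Our first result says that nothing else is needed.

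\begin{thm}[Existence and uniqueness]\label{thm:flow}
For every choice of sources a max-linear flow exists, and the joint law of its fields $Z^\lambda$ is unique.
\end{thm}

\begin{thm}[Scaling limit of the metric]\label{thm:main}
For each $\ell$, let $o_1,\dots,o_k,v_1,\dots,v_{k'}$ be distinct vertices. Assume that $\mathbf p(o_i)\to(s_i,Y_i)$ and $\mathbf p(v_j)\to(t_j,Y_j')$, where all times lie in $(0,\sT)$ and $s_i\ne t_j$ for all $i,j$. Then the array $(X(o_i,v_j):s_i<t_j)$ converges in law to a real-valued array as $\ell\to\infty$. Its law is determined by
\begin{equation}\label{eq:main}
 \pr\bigl(X(o_i,v_j)<-\log\lambda_{ij}\text{ for all }i,j\bigr)\longrightarrow
 \E\prod_{j=1}^{k'}\cL\bigl(Z^{\lambda_{\cdot j}}(t_j,Y'_j)\bigr).
\end{equation}
Here $(\lambda_{ij})$ is any matrix with positive rational entries, $\lambda_{\cdot j}$ is its $j$th column, and $(Z^\lambda)$ is the max-linear flow with sources $(s_i,Y_i)$.
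\end{thm}

By translation invariance, positivity of the times is no restriction. For one source the limit is explicit.

\begin{cor}[One source]\label{cor:one}
Let $v_1,\dots,v_{k'}$ be distinct vertices with $\mathbf p(v_j)\to(t_j,Y'_j)$ and $t_j>0$. Then
\[
 \bigl(X(0,v_j)\bigr)_j\Longrightarrow\bigl(\log D_0+\log\cZ^\xi(0,0;t_j,Y'_j)+\log D_j+G_j\bigr)_j,
\]
where the $D_j$ are copies of $D$, the $G_j$ are standard Gumbel variables, and these variables and $\xi$ are independent.
\end{cor}

\begin{rem}[The noise is not common]
For $k\ge2$, the noises $\xi^\lambda$ cannot all coincide. If they did, each jump would be proportional to $\lambda\mapsto Z^\lambda(t,Y)$. After the last source time this map would be linear with positive coefficients, which contradicts \eqref{eq:maxlin}. So the limit of the metric is not obtained by running one polymer from several starting points.
\end{rem}

\begin{rem}[Universality and the torus]
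The norm and the direction enter the limit only through the law of $D$. The dynamics of the flow depend only on $d$. With high probability, the growth processes in the proof stay within distance $CL^3$ of the origin; see the proof of Proposition~\ref{prop:barrier}. Hence the results also hold on the $\ell$-spread-out torus $(\Z/n\Z)^d$ when $n\ge C'\ell L^3$, where $C'$ depends on the limiting points.
\end{rem}

\subsection{Roadmap for the proofs}
We give source $i$ the head start $\kappa_L^{-1}\log\lambda_i$ and follow the resulting cluster in a moving frame. Each vertex has a height $x$ in this frame. The sources enter at height $L+O(1)$, and the cluster saturates at height $O(1)$. In between, the density of infected vertices is close to
\[
 w_0\,Z^\lambda(t,Y)\,\frac L\pi\sin\Bigl(\frac{\pi x}L\Bigr)e^{-x}.
\]

\subsubsection{One cluster}
We apply the generator to a product over the infected vertices that approximates $e^{-\ip{Z^\lambda_t,g}}$. Near height $L$ its factors are given by the travelling wave, and this produces the term $Zg\log g$. Near height $0$ the cluster itself is close to the travelling wave, and saturation produces the term $Zg\log Z$. The sum $Zg\log(Zg)$ is the Laplace exponent of multiplicative Cauchy noise. Most of the work lies in justifying the second term, because the limiting field is unbounded in space-time and has infinite mean.

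\subsubsection{All clusters together}
We colour each vertex by the source that reaches it first. In the limit only one colour jumps at a time, and monotonicity turns this into \eqref{eq:maxlin}. The jumps then define a spectral measure $M$ with $Z^\lambda=\int\max_i(\lambda_i\theta_i)\,M(\mathrm d\theta)$. We pair it with the spectral measure $M'$ of an independent flow run backwards from the targets, using the kernel $\max_{i,j}\theta_i\lambda_{ij}\theta'_j$. The two generators agree on the exponential of this pairing, which gives uniqueness.

\subsection{Literature review}
\begin{enumerate}[\upshape a)]
\item \textbf{Spread-out and mean-field models.}
On the complete graph the limit is a Gumbel variable shifted by two martingale limits \cite{Ja,BH}. Dey and Kim extended this to the macroscopic spread-out cycle \cite{DK}, and then to a class of mean-field kernels that includes macroscopic spread-out tori \cite{DK2}. Corollary~\ref{cor:one} has the same endpoint structure, with derivative martingales and an additional bulk term. For branching random walk in $\R^d$, where there is no saturation, first-passage times are studied in \cite{BCMZ,BZ}.

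\item \textbf{Pulled fronts.}
Brunet and Derrida \cite{BD} predicted the correction $\eps_L$ to the speed. It was proved for one-dimensional models in \cite{BG,MMQ}. The time scale $L^3$ and the L\'evy fluctuations in one dimension were predicted in \cite{BDMM}, and Maillard \cite{Ma} proved them for $N$-particle branching Brownian motion. The sine weight and the use of an upper barrier come from Berestycki, Berestycki and Schweinsberg \cite{BBS}. An exactly solvable last-passage front is treated in \cite{BD2,CQR}. For the physics of pulled fronts in higher dimensions, see \cite{TvS,Mo}. Reading the position of a front from a Laplace transform of the nonlinear term, as we do in Lemma~\ref{lem:wave}, is in the spirit of \cite{BBD}.

\item \textbf{Heat equations with L\'evy noise.}
The field \eqref{eq:polymer} is constructed and studied in \cite{BL,BCL}. The space-dependent truncation in Section~\ref{ssec:she} is due to Chong \cite{Ch}. The term $Zg\log g$ is the branching mechanism of the superprocess of \cite{FS}. We recover the noise from the jumps as in Mytnik \cite{My2}, and our use of self-duality for uniqueness follows the idea of \cite{My1}. Spectral measures of max-stable laws go back to \cite{dHR}.
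\end{enumerate}
I know of no earlier limit theorem for the fluctuations of spread-out first-passage percolation in $d\ge2$ outside the mean-field regime, and of no earlier appearance of the max-linear flow.

\subsection{Notations}
Limits are taken as $\ell\to\infty$. Constants $c,C$ do not depend on $\ell$. A quantity is \emph{negligible} if it is $O(L^{-n})$ for every $n$. We write $\ip Y=(1+|Y|^2)^{1/2}$, and $\ip{\mu,f}$ for an integral. For vectors indexed by sources, $|\theta|$ is the maximum norm and $\lambda\theta$ is the coordinatewise product. Convolution with $J$ is also denoted by $J$; for functions on $\R$ this means $Jw(x)=\int w(x+b\cdot v)J(\mathrm dv)$. The average over the $N$ neighbours of a vertex is $J_\ell$. We fix
\[
 q=1+\frac1{8d},\qquad q'=\frac{1+q}2,\qquad P_\delta(s,Y)=\delta^{-1}\omega(s/\delta)\,p_s(Y),
\]
where $\omega$ is a smooth probability density supported in $[1,2]$. For a purely discontinuous martingale $\mathsf M$ started at zero, the Burkholder--Davis--Gundy inequality gives
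\begin{equation}\label{eq:bdg}
 \E|\mathsf M_t|^q\le C\,\E\sum_{s\le t}|\mathsf M_s-\mathsf M_{s-}|^q .
\end{equation}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects facts about the wave, the heat equation and the growth process. Section~\ref{sec:moments} proves the moment bounds, and Section~\ref{sec:local} identifies the profile of the front. Section~\ref{sec:mp} shows that every subsequential limit is a max-linear flow. Sections~\ref{sec:dual} and~\ref{sec:end} prove the two theorems. Section~\ref{sec:open} lists open problems.

\section{Preliminary results}\label{sec:prelim}

\subsection{The travelling wave}

\begin{lem}\label{lem:wave}
Equation \eqref{eq:fixed} has a positive solution, unique up to a constant factor, and exactly one factor gives \eqref{eq:w}. For this choice $-\kappa w'=(1-w)Jw$, and for some $\beta\in(0,q-1)$,
\begin{equation}\label{eq:wtail}
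 w(x)=w_0(x+\fc)e^{-x}+O\bigl(e^{-(1+2\beta)x}\bigr)\qquad(x\to\infty).
\end{equation}
Moreover, for $A>0$,
\begin{equation}\label{eq:loss}
 \frac2{w_0\sigma^2}\int_\R xe^x\,(wJw)(x-\log A)\dd x=A(\log A+\fc).
\end{equation}
\end{lem}

\begin{proof}
The $s$th moments of the two weights in \eqref{eq:fixed} add up to $(1+\varphi(sb))/(1+\kappa s)$. At $s=1$ this function equals one and has derivative zero. In this case Durrett and Liggett \cite[Theorems 1, 2 and 2.18]{DL} show that a non-zero non-negative solution exists, is unique up to scale, and satisfies $1-\cL(A)\sim cA\log(1/A)$ as $A\downarrow0$. The probability that $D=0$ equals its own square, so it vanishes. Conditioning on $E$ gives
\[
 1-w(x)=\int_0^\infty e^{-s}\bigl((1-w)(1-Jw)\bigr)(x+\kappa s)\dd s,
\]
and differentiation gives the wave equation.

Put $f=wJw$ and $\hat f(s)=\int e^{sx}f(x)\dd x$. Both $f$ and $f'$ are bounded, and they are $O(x^2e^{-2x})$ at $+\infty$. So $\hat f$ is analytic for $0<\Re s<2$ and is $O(1/|s|)$ on closed substrips. For $0<\Re s<1$ the wave equation reads
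\begin{equation}\label{eq:laplace}
 \bigl(\varphi(sb)-\kappa s\bigr)\hat w(s)=\hat f(s).
\end{equation}
Near $s=1$, the first factor is $\frac12\sigma^2(s-1)^2+\sigma^2\fc(s-1)^3+O(|s-1|^4)$. It has no other zero on $\Re s=1$, because $\Re\varphi(sb)<\kappa$ there, and it grows linearly in $|\Im s|$. We can therefore move the inversion contour to $\Re s=1+2\beta$ for small $\beta$. This gives $w(x)=(w_0x+w_1)e^{-x}+O(e^{-(1+2\beta)x})$ with $w_0=2\hat f(1)/\sigma^2$. Rescaling $D$ translates $w$, and exactly one translate has $w_1=w_0\fc$. For that translate, expanding \eqref{eq:laplace} at $s=1$ gives $\hat f'(1)=\frac12w_0\sigma^2\fc$. The integral in \eqref{eq:loss} equals $A(\hat f(1)\log A+\hat f'(1))$, which proves \eqref{eq:loss}.
\end{proof}

\subsection{The heat equation with Cauchy noise}\label{ssec:she}
Let $\xi$ be a Cauchy noise that is Poisson relative to a filtration. Let $\vartheta_n$ be the time of its first atom with $\upsilon>n\ip Y^d$. Since $d>m$, we have $\pr(\vartheta_n\le\sT)\le C/n$. Most of the next proposition is known \cite{BL,BCL,Ch}. We include a proof because we need the dependence on $n$.

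\begin{prop}\label{prop:she}
\begin{enumerate}[\upshape a)]
\item The limit \eqref{eq:polymer} exists in probability, is almost surely positive, and satisfies
\begin{equation}\label{eq:shemoment}
 \E\bigl[\cZ^\xi(s,Y;t,Y')^q;\ \vartheta_n>\sT\bigr]\le Ce^{\sqrt n}(t-s)^{-1/4}e^{(|Y|+|Y'|)/4}p_{t-s}(Y'-Y).
\end{equation}
\item The field $\cZ=\cZ^\xi(s,Y;\cdot)$ is continuous in probability on $\{t>s\}$, and $P_\delta*\cZ\to\cZ$ in probability at each such point as $\delta\downarrow0$.
\item Let $a_i\ge0$ be $\cF_{s_i}$-measurable. Then $Z=\sum_ia_i\cZ^\xi(s_i,Y_i;\cdot)$ defines a c\`adl\`ag process of finite measures, and for $g\in C_b^2$,
\begin{equation}\label{eq:weak}
\begin{split}
 \ip{Z_t,g}={}&\sum_{s_i\le t}a_ig(Y_i)+\int_0^t\ip{Z_s,\tfrac12\Delta g+(\gE-1)g}\dd s\\
 &+\int_{s\le t}\upsilon\,g(Y)Z(s,Y)\bigl(\xi(\mathrm ds,\mathrm dY,\mathrm d\upsilon)-\ind_{\upsilon\le1}\upsilon^{-2}\dd s\dd Y\dd\upsilon\bigr).
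\end{split}
\end{equation}
Conversely, let $Z\ge0$ be predictable, with $\iint Z^q\ip Y^{-\alpha}<\infty$ almost surely for some $\alpha$. If it satisfies \eqref{eq:weak} for $g\in C_c^\infty$ and almost every $t$, then it agrees with this solution almost everywhere.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\dot\xi_n$ be the compensated sum of $\upsilon\delta_{(t,Y)}$ over the atoms with $\upsilon\le n\ip Y^d$, plus the drift $(\log(n\ip Y^d)+\gE-1)\dd t\dd Y$. Before $\vartheta_n$ it is the noise in \eqref{eq:weak}. For predictable $f$, put
\[
 \cI f(t,Y')=\int_{s<t}p_{t-s}(Y'-Y)f(s,Y)\,\dot\xi_n(\mathrm ds,\mathrm dY).
\]
We use \eqref{eq:bdg} for the martingale part, Jensen's inequality for the drift, and $p_t^q\le Ct^{-1/4}p_t$. This gives
\[
 \E|\cI f(t,Y')|^q\le C\iint_{s<t}(t-s)^{-1/4}p_{t-s}(Y'-Y)\,(n\ip Y)^{1/8}\,\E|f(s,Y)|^q\dd s\dd Y.
\]
Iterate this kernel $j$ times. The time integrals contribute at most $C^j(j!)^{-3/4}(t-s)^{-1/4}$. The space integrals give $p_{t-s}(Y'-Y)$ times the mean of a product of $j$ weights along a Brownian bridge. Apply $a^{j/8}\le(j!)^{1/4}e^{\sqrt a/4}$ to $n$ and to the maximum of $\ip\cdot$ along the bridge. The $j$th iterate is then at most $C^j(j!)^{-1/4}$ times the right side of \eqref{eq:shemoment}.

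Let $p=p_{\cdot-s}(\cdot-Y)$. It follows that $\sum_j\cI^jp$ converges in $L^q$, obeys the bound in \eqref{eq:shemoment}, and solves $\cZ=p+\cI\cZ$. Deleting the compensated atoms with $\upsilon\le\iota$ changes the series by $O(\iota^{(q-1)/q})$ in $L^q$. After this deletion the series converges absolutely, and the drift terms sum to an exponential. On $\{\vartheta_n>\sT\}$ the result is the expression under the limit in \eqref{eq:polymer}. This proves convergence and \eqref{eq:shemoment}.

Let $\cZ_{\le\iota}$ be the series built from only the compensated atoms with $\upsilon\le\iota$. Dropping terms in \eqref{eq:polymer} gives $\cZ\ge(\iota e^{\gE-1})^{t-s}\cZ_{\le\iota}$. The same estimate gives $\cZ_{\le\iota}\to p$ in $L^q$ as $\iota\downarrow0$. Hence $\cZ>0$ almost surely.

Before $\vartheta_n$, the difference $\cZ(t,Y')-p_h*\cZ(t-h,\cdot)(Y')$ is the part of $\cI\cZ$ that comes from $[t-h,t]$. By \eqref{eq:shemoment}, its $L^q$ norm tends to zero with $h$, locally uniformly. This gives b).

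Before $\vartheta_n$, the stochastic Fubini theorem makes \eqref{eq:weak} equivalent to the mild equation $Z=\sum_ia_ip_{\cdot-s_i}(\cdot-Y_i)+\cI Z$. This gives the first half of c). Given two solutions, stop at $\vartheta_n$, or when the integral $\iint Z^q\ip Y^{-\alpha}$ of either one reaches $n$. The stopped difference $f$ satisfies $|f|\le|\cI f|$ almost everywhere. Iterate $j$ times, integrate against $e^{-|Y'|}\dd t\dd Y'$, and let $j\to\infty$. This gives $f=0$. Finally let $n\to\infty$.
\end{proof}

\subsection{The growth process in the moving frame}\label{ssec:growth}
Take sources $o_i$ as in Theorem~\ref{thm:main}, and delete from the graph a bounded number of other vertices. Fix $\lambda\in[0,\infty)^k\setminus\{0\}$. Source $i$ is switched on at time $\tau_i=(b\cdot o_i-\log\lambda_i)/\kappa_L$. The infected set is
\[
 \eta_\tau=\eta^\lambda_\tau=\bigl\{v:\ \min_i\bigl(\tau_i+NT(o_i,v)\bigr)\le\tau\bigr\},
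\]
with passage times computed in the graph after deletion. The \emph{colour} of an infected vertex is the minimizing index. A healthy vertex is infected at rate
\[
 u(\tau,v)=N^{-1}\#\{v'\in\eta_\tau:0<\|v-v'\|\le1\}.
\]
It receives colour $i$ at rate $u^i$, defined by counting only the neighbours of colour $i$. We use these formulas for all $v\in\R^d$, and put
\[
 \Lambda(\tau,v)=\int_0^\tau u(s,v)\dd s,\qquad \bar u=1-e^{-\Lambda}.
\]
We use the coordinates
\[
 x=L+b\cdot v-\kappa_L\tau,\qquad y=Q(v-\mathsf a\tau),\qquad z=(x,y),\qquad t=\gamma\tau,\qquad Y=\pi L^{-3/2}y,
\]
and move between them freely. Source $i$ enters at height $x=L+\log\lambda_i$, and its coordinates $(t,Y)$ at that moment tend to $(s_i,Y_i)$. Define
\[
 \ip{\nu_\tau,\Phi}=\sum_{v\in\eta_\tau}e^{x-L}\Phi(\tau,z),\qquad
 S_B(x)=\frac B\pi\sin\frac{\pi x}B,\qquad
 \ip{Z_\ell(t),g}=w_0\ip{\nu_\tau,\ind_{0\le x\le L}\,S_L(x)g(Y)}.
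\]
Let $Z^i_\ell$ be the part of $Z_\ell$ carried by colour $i$.

In the coordinates $z$, the lattice has density $\ell^d\sigma^{-d}(\det\Sigma)^{1/2}$. By \eqref{eq:L}, the counting measure times $e^{-L}$ is therefore a discretization of
\begin{equation}\label{eq:density}
 \frac{\mathrm dz}{w_0^2c_L}=\frac{2\gamma}{w_0^2\sigma^2}\dd x\dd Y .
\end{equation}
Define $\cA$ by $(\partial_\tau+J_\ell)(e^x\Phi)=e^x\cA\Phi$, where $\partial_\tau$ on the left is taken at fixed $v$. By the symmetry of $J_\ell$, Dynkin's formula reads
\begin{equation}\label{eq:dynkin}
 \mathrm d\ip{\nu_\tau,\Phi}=\ip{\nu_\tau,\cA\Phi-u\Phi}\dd\tau+\mathrm d\mathsf M_\tau+\text{source terms}.
\end{equation}
The martingale $\mathsf M$ jumps by $e^{x-L}\Phi$ at each infection. Source $i$ contributes $\lambda_i\Phi$, unless it is already infected. Each deleted vertex adds a drift $-ue^{x-L}\Phi$. This is non-positive if $\Phi\ge0$, and it is negligible by \eqref{eq:crude} below, so we omit such terms throughout.

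Taylor's formula and the choice of $Q$ give
\begin{equation}\label{eq:taylor}
 \cA\Phi=\partial_\tau\Phi+\tfrac12\sigma^2\Delta_z\Phi+\eps_L(\Phi+\partial_x\Phi)+O(|\nabla_z^3\Phi|)+O\bigl(\ell^{-1}(|\Phi|+|\nabla_z\Phi|)\bigr).
\end{equation}
The error terms are suprema over a ball of radius $\rho:=1+\max_{\|v\|\le1}|(b\cdot v,Qv)|$. The third-order error equals $\cA_3\Phi+O(|\nabla^4_z\Phi|)$, where $\cA_3$ is homogeneous of order three with constant coefficients. The coefficient of $\partial_x^3$ in $\cA_3$ is $\sigma^2\fc$.

\section{Moment control}\label{sec:moments}

\subsection{A barrier}
For a large constant $R$, put
\[
 r(t,Y)=e^{2t}\bigl(R+d\log\ip Y\bigr),\qquad g_R=e^{-r},\qquad B=L+r,\qquad
 \cD=\{|v|\le L^4,\ x\le B-2\rho\}.
\]
In $\cD$ we have $r=O(\log L)$. Call a positive function $g(t,Y)$ \emph{admissible} if $|\nabla^jg|\le CL^{j/2}g$ for $j\le3$ and $\partial_tg\le CLg$. Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For admissible $g_1,g_2$ and $\iota\in\{0,1\}$, set
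\begin{equation}\label{eq:Phi}
 \Phi=\chi(x)\Bigl[g_1S_B(x)+C_0(g_1+g_2)\frac{x(B-x)}{L^2}+\iota g_2\bigl(1-e^{-\beta(B-x)}\bigr)\Bigr].
\end{equation}

\begin{lem}\label{lem:super}
There are $C_0,C_1,c>0$, independent of $R$, such that the following holds in $\cD$ for large $\ell$. If $x\ge2\rho$, then
\[
 \cA\Phi\le\gamma S_B\bigl[(\partial_t+\tfrac12\Delta+r)g_1+C_1(g_1+g_2)\bigr]-cg_2\bigl(L^{-2}+\iota e^{-\beta(B-x)}\bigr).
\]
If $x<2\rho$, then $\cA\Phi\le C_1(g_1+g_2)$.
\end{lem}

\begin{proof}
Each $y$-derivative of an admissible function costs a factor $O(L^{-1})$. Also $\nabla^j_yB=O(L^{-3j/2})$ and $\partial_\tau B=O(L^{-3}\log L)$. Put $P=x(B-x)/L^2$, so that $0\le P\le CS_B/L$. For admissible $g$ we obtain
\begin{align*}
 \cA(gS_B)&\le\gamma S_B(\partial_t+\tfrac12\Delta+r)g+CL^{-2}g,\\
 \cA(gP)&\le-\tfrac12\sigma^2L^{-2}g+C\gamma S_Bg,\\
 \cA\bigl(g(1-e^{-\beta(B-x)})\bigr)&\le CL^{-2}g-cge^{-\beta(B-x)}.
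\end{align*}
The first line follows from \eqref{eq:taylor} and $\eps_L-\sigma^2\pi^2/(2B^2)\le\gamma r$. The second follows from \eqref{eq:taylor} and $\partial_x^2P=-2L^{-2}$. The third uses
\[
 \cA e^{\beta x}=\bigl(\varphi((1+\beta)b)-(1+\beta)\kappa+o(1)\bigr)e^{\beta x},
\]
where the constant is positive by strict convexity of $\varphi$. Add the three bounds with $C_0$ large. The bound for $x<2\rho$ is immediate.
\end{proof}

Let $\Phi_R$ be \eqref{eq:Phi} with $g_1=g_2=g_R$ and $\iota=1$. Let $\varsigma$ be the first time at which $t=\sT$, or an infected vertex lies outside $\cD$, or $\ip{\nu_\tau,\Phi_R}\ge1$. Define the occupation measure $\cO=\ind_{\tau<\varsigma}\dd\tau\,\nu_\tau$.

A \emph{box} is a set $\{|t-t_0|\le L^{-1},\ |Y-Y_0|\le L^{-1/2}\}$. Suppose that $f(t,Y)\ge0$ varies by at most a bounded factor on each box. Since $\eta_\tau\subset\V$, \eqref{eq:density} gives, for each fixed $j$,
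\begin{equation}\label{eq:bottom}
 \int\ind_{x<2\rho}(1+|x|)^jf\dd\cO\le C\iint f\dd t\dd Y.
\end{equation}

\begin{prop}\label{prop:barrier}
We have $\limsup_\ell\pr(\gamma\varsigma<\sT)\le CRe^{-R}$, with $C$ independent of $R$, and
\begin{equation}\label{eq:occ}
 \E\int g_R\bigl(L^{-2}+e^{-\beta(B-x)}\bigr)\dd\cO\le C.
\end{equation}
For $\tau<\varsigma$ and all $v\in\R^d$,
\begin{equation}\label{eq:crude}
 \ip{Z_\ell(t),g_R}\le C,\qquad u+\Lambda\le L^Ce^{-x}.
\end{equation}
\end{prop}

\begin{proof}
For $\Phi_R$, the bracket in Lemma~\ref{lem:super} is $(-r+O(1))g_R$, which is negative when $R$ is large. Up to and including time $\varsigma$, we have $\Phi_R\ge0$ at all infected vertices. The sources contribute $O(Re^{-R})$ to \eqref{eq:dynkin}, and $\iint g_R=O(e^{-R})$. So \eqref{eq:dynkin} and \eqref{eq:bottom} give \eqref{eq:occ} and $\E\ip{\nu_\varsigma,\Phi_R}\le CRe^{-R}$.

For a fixed vertex, $x-B$ decreases in time. Hence the barrier can only be crossed by a new infection, and the new vertex has $e^{x-L}\Phi_R\ge c$. Markov's inequality thus bounds the probability of stopping for any reason other than $|v|>L^4$. Domination by a branching random walk gives $\E\sum_{v\in\eta_\tau}e^{|v|}\le e^{CL^3}$ for $t\le\sT$. So with high probability $|v|\le C'L^3$ for all infected $v$.

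The first bound in \eqref{eq:crude} follows from $S_L\le S_B$ on $[0,L]$. Since $\Phi_R\ge L^{-C}$ in $\cD\cap\{x\ge1\}$, we have $\ip{\nu_\tau,1}\le L^C$ before $\varsigma$. Hence $u\le L^Ce^{L-x}/N\le L^{C'}e^{-x}$. Integrating in time gives the bound on $\Lambda$.
\end{proof}

From now on $R$ is fixed, and constants may depend on it.

\subsection{Local bounds}
The letter $\alpha$ denotes an exponent that depends only on $d$ and $\sT$, and may increase from line to line. A family of functions $f_\ell\ge0$ on $[0,\sT]\times\R^m$ is \emph{tame} if, for large $\ell$,
\begin{enumerate}[\upshape i)]
\item $\iint f_\ell\ip Y^{-\alpha}\le C$, and
\item for each $h>0$, we have $f_\ell\le C_h\ip Y^\alpha$ at times at distance at least $h$ from all $s_i$.
\end{enumerate}
A family of measures is tame if its averages over boxes are tame. Put
\[
 \cK(s,Y)=(|s|+L^{-1})^{-m/2-1/4}\Bigl(1+\frac{|Y|}{(|s|+L^{-1})^{1/2}}\Bigr)^{-\alpha_*},
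\]
where $\alpha_*$ exceeds each exponent $\alpha$ below by at least $d$. This kernel varies by a bounded factor on boxes. For $1\le j\le q$, the functions $\cK^j\ip Y^\alpha$ are uniformly integrable on $[-\sT,\sT]\times\R^m$. Splitting a convolution at $|s|=h/2$ shows that $\cK^j*\mu$ is a tame function whenever $\mu$ is tame.

Let $\mu_\ell$ be the $(t,Y)$-marginal of $\E[e^{-\beta(B-x)}\cO]$. Let $\Upsilon(t,Y)$ be the $\cO$-mass of the box centred at $(t,Y)$, divided by $L^2$ times the volume of the box.

Suppose that $|\Phi|\le(1+|L-x|)f(t,Y)$, where $f$ varies by a bounded factor on boxes. The increment of the stopped martingale in \eqref{eq:dynkin} over a time interval $I$ then satisfies
\begin{equation}\label{eq:mart}
 \E|\mathsf M(I)|^q\le C\,\E\int_Ie^{(q-1)(x-L)}(1+|L-x|)^qf^q\dd\cO\le C\int_If^q\ip Y^\alpha\dd\mu_\ell.
\end{equation}
This follows from \eqref{eq:bdg}, from $\beta<q-1$, and from $x\le L+r$.

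\begin{lem}\label{lem:tame}
The measures $\mu_\ell$ and the functions $\E\Upsilon^q$ are tame.
\end{lem}

\begin{proof}
Fix $(t_0,Y_0)$, and let $\mathsf B$ be a Brownian motion in $\R^m$. Put
\begin{align*}
 g_2(t,Y)&=L^{1+m/2}\exp\bigl(-\ip{L(t-t_0)}-\ip{\sqrt L\,(Y-Y_0)}\bigr),\\
 g_1(t,Y)&=C_1\E\int_t^{\sT+1}\exp\Bigl(\int_t^s\bigl(C_1+r(s',Y+\mathsf B_{s'-t})\bigr)\dd s'\Bigr)g_2(s,Y+\mathsf B_{s-t})\dd s.
\end{align*}
By the Feynman--Kac formula, the bracket in Lemma~\ref{lem:super} vanishes. The spatial derivatives of $r$ are bounded. So differentiation under the expectation, together with $\partial_tg_1\le-\frac12\Delta g_1$, shows that $g_1$ is admissible with constants independent of $C_1$. The exponential factor is at most $C\sup_{s'}\ip{Y+\mathsf B_{s'-t}}^\alpha$. Conditioning on the endpoint of the Brownian path therefore gives
\[
 g_1+L^{-1}g_2\le C\ip{Y_0}^\alpha\,\cK(t_0-t,Y_0-Y).
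\]
By \eqref{eq:dynkin} and \eqref{eq:bottom},
\[
 c\int g_2\bigl(L^{-2}+\iota e^{-\beta(B-x)}\bigr)\dd\cO\le\text{source terms}+C\ip{Y_0}^\alpha+\mathsf M_\varsigma.
\]

First take $\iota=1$ and take expectations. When $t_0$ is at distance at least $h$ from all $s_i$, the source terms are at most $C_h\ip{Y_0}^\alpha$. Together with \eqref{eq:occ}, this shows that $\mu_\ell$ is tame.

Next take $\iota=0$. Then $\Phi\le C(B-x)(g_1+L^{-1}g_2)$ for $x\le B$. By \eqref{eq:mart},
\[
 \E\Upsilon(t_0,Y_0)^q\le C\ip{Y_0}^\alpha\Bigl(1+\cK^q*\Bigl(\ip Y^\alpha\mu_\ell+\sum_i\delta_i\Bigr)(t_0,Y_0)\Bigr),
\]
where $\delta_i$ is the unit mass at the point where source $i$ enters. The right side is tame.
\end{proof}

\subsection{The amplitude of the front}
Let $L_1=L/(\log L)^2$. Consider smooth functions $\psi$ on $\R^d$ that are odd in $x$, with $\psi$ and each of its derivatives $O(e^{-|z|/5})$. The main example is $\psi_*(z)=xe^{-\ip z/4}$. Put
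\[
 I(\psi)=\int_{x>0}x\psi(z)\dd z,\qquad \psi_1(z)=L_1^{-d-1}\psi(z/L_1),\qquad
 A^\psi(t_0,Y_0)=w_0c_L\ip{\nu_{\tau_0},\psi_1(x,y-y_0)}.
\]
To study $A^\psi$ we use the test function
\[
 \Phi^\psi(\tau,z)=c_Le^{\eps_Ln}\sum_{j\in\Z}\bigl(e^{n\sigma^2\Delta_z/2}\psi_1\bigr)(x+2jL,\,y-y_0),\qquad n=\tau_0-\tau\ge0.
\]
It solves $(\partial_\tau+\frac12\sigma^2\Delta_z+\eps_L)\Phi^\psi=0$, and it is odd about $x=0$ and about $x=L$. In what follows $\cK$ stands for $\cK(t_0-t,Y_0-Y)$.

\begin{lem}\label{lem:amp}
\begin{enumerate}[\upshape a)]
\item We have $|\Phi^\psi|\le C\min(|x|,|L-x|)\,\cK$ and $|\cA\Phi^\psi|\le CL^{-2}\cK$.
\item For fixed $\delta>0$, uniformly for $t_0-t\in[\delta,2\delta]$,
\[
 \Phi^\psi=S_L(x)\bigl(I(\psi)p_{t_0-t}(Y-Y_0)+o(1)e^{-|Y-Y_0|}\bigr).
\]
\item The functions $\E[|A^{\psi_*}|^q;\gamma\varsigma=\sT]$ are tame.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that $|\nabla_z^j\Phi^\psi|\le CL^{1-j}\cK$ for $j\le3$. For $n\le L^2$, the definition gives the bound $Cc_LL_1^{-d-1-j}e^{-|y-y_0|/(2L)}$. This is enough because $(L/L_1)^{d+4}\le L^{1/4}$. For $n\ge L^2$, expand in a sine series:
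\[
 \Phi^\psi=c_L\sum_{l\ge1}e^{-(l^2-1)\eps_Ln}\sin\frac{l\pi x}L\,\bigl(e^{n\sigma^2\Delta_y/2}a_l\bigr)(y-y_0),\qquad
 a_l(y)=\frac2L\int_0^\infty\sin\frac{l\pi x}L\,\psi_1(x,y)\dd x.
\]
Here $|a_l(y)|\le ClL^{-2}L_1^{-m}e^{-c|y|/L_1}$ and $\int a_1=2\pi L^{-2}(I(\psi)+o(1))$. This proves the claim. It also proves b), since $|\sin l\phi|\le l|\sin\phi|$. Part a) follows from the claim, oddness and \eqref{eq:taylor}.

By \eqref{eq:crude}, the terms $j\ne0$ of $\Phi^\psi$ are negligible at time $\tau_0$. On $\{\gamma\varsigma=\sT\}$, formula \eqref{eq:dynkin} on an interval $I=[\tau',\tau_0]$ gives
\begin{equation}\label{eq:duhamel}
 \frac{A^\psi(t_0,Y_0)}{w_0}=\ip{\nu_{\tau'},\Phi^\psi}+\text{source terms}-\int_Iu\Phi^\psi\dd\cO+O\Bigl(\iint_{I'}\cK\Upsilon\Bigr)+\mathsf M(I),
\end{equation}
up to a negligible error. Here $I'$ is the interval $\gamma I$ enlarged by $L^{-1}$ at each end.

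For c), take $\tau'=0$ and $\psi=\psi_*$. The Dirichlet heat flow in the slab $0<x<L$ preserves positivity. Hence $\Phi^{\psi_*}\ge0$ there, up to a negligible multiple of $\cK$. The region $x<0$ contributes $O(1)$ to the integral of $u\Phi^{\psi_*}$, by \eqref{eq:bottom}. The region $x>L$ is negligible, by \eqref{eq:crude}. So the term containing $u$ in \eqref{eq:duhamel} is at most $C$. Also $A^{\psi_*}\ge-C$, since $\psi_*$ is negative only for $x<0$. The remaining terms have tame $q$th moments, by Lemma~\ref{lem:tame}, Jensen's inequality and \eqref{eq:mart}.
\end{proof}

We use the delayed amplitudes
\[
 A_\ell(t,Y)=\frac{A^{\psi_*}(t-\gamma L_1^2,Y)_+}{I(\psi_*)},\qquad \bar A(t,Y)=1+|A^{\psi_*}(t-\gamma L_1^2,Y)|.
\]

\section{Local equilibrium at the front}\label{sec:local}

\subsection{The deterministic equation}
Put $L_0=L/(20d)$ and $U=e^x\bar u$.

\begin{lem}\label{lem:sellke}
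Outside an event of probability $o(1)$, the following hold for all $\tau<\varsigma$. No source is infected before it is switched on, and
\begin{equation}\label{eq:kendall}
 u=J\bar u+O(\ell^{-1/8}),\qquad \partial_\tau\bar u=(1-\bar u)J\bar u+O(\ell^{-1/8}).
\end{equation}
If $f$ is supported in $\{x\le L_0\}$ and has supremum and Lipschitz constant at most $L^C$, then $\ip{\nu_\tau,f}-(w_0^2c_L)^{-1}\int Uf\dd z$ is negligible.
\end{lem}

\begin{proof}
The claim about the sources follows from \eqref{eq:crude}. For any other vertex, let $E_v$ be the value of $\Lambda(\cdot,v)$ at its infection time. These are independent $\mathrm{Exp}(1)$ variables, as in Sellke's construction \cite{Se}, and $v\in\eta_\tau$ if and only if $E_v\le\Lambda(\tau,v)$.

Cover $\{|v|\le2L^4\}$ by disjoint cubes with $\lfloor\sqrt\ell\rfloor^d$ lattice points each. By the Dvoretzky--Kiefer--Wolfowitz inequality and a union bound, with high probability the empirical distribution function of the $E_v$ in every cube is uniformly within $\ell^{-1/8}$ of the exponential one. On a cube, $u$ oscillates by $O(\ell^{-1/2})$, so $\Lambda$ oscillates by $O(L^3\ell^{-1/2})$. Hence at all times the infected fraction of a cube is $\bar u+O(\ell^{-1/8})$. Now sum over the cubes, using \eqref{eq:density} and $e^{L_0}\le L^C\ell^{1/20}$.
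\end{proof}

Let $\Omega_R$ be the event that $\gamma\varsigma=\sT$ and these conclusions hold, and write $\E_R[\,\cdot\,]=\E[\,\cdot\,;\Omega_R]$. The quantities $Z_\ell$, $A_\ell$ and $\bar u$ do not depend on $R$. By Proposition~\ref{prop:barrier}, it is enough to prove their tightness, or their convergence in probability, on each $\Omega_R$.

\subsection{A boundary estimate}
On a time interval of length $3L_1^2$, replacing the speed $\kappa_L$ of the frame by $\kappa$ changes $x$ by $o(1)$. We make this replacement when we apply the next lemma. It changes each $A^\psi$ that we use by $o(1)(1+|A^{\psi_*}|)$.

\begin{lem}\label{lem:compare}
Suppose that $0\le V\le\min(1,L^Ce^{-x})$ on $\{x\le L_0+\rho\}$, and that $\partial_\tau V\le JV+C\ell^{-1/8}$ at fixed $v$. Let $h\ge1$ be fixed, $n\in[L_1^2,2L_1^2]$ and $-h\le x\le L_0/2$. Then
\[
 e^xV(\tau,z)\le e^{-h}+\frac{C_h(1+|x|)}{L_1^{d+2}}\int_{x'\le L_0}(1+|x'|)\,e^{-|z-z'|/(2L_1)}\,e^{x'}V(\tau-n,z')\dd z'+o(1).
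\]
\end{lem}

\begin{proof}
Let $\mathsf X$ be the centred compound Poisson process that jumps by $-(b\cdot v,Qv)$ at rate $e^{b\cdot v}J(\mathrm dv)$. Up to a negligible error, $(e^xV)(\tau-s,\mathsf X_s)$ is a submartingale until its height leaves $(-h,L_0)$. An exit at the bottom contributes at most $e^{-h}$. An exit at the top before time $n$ has probability at most $Ce^{-cL/L_1}$, which is negligible.

Move the lower boundary to $0$, and let $\vartheta$ be the time at which it is reached. It remains to show that
\begin{equation}\label{eq:killed}
 \pr_z(\mathsf X_n\in\mathrm dz',\ \vartheta>n)\le C(1+x)(1+x')\,n^{-1-d/2}e^{-|z-z'|/\sqrt n}\dd z',
\end{equation}
apart from a measure of mass $Ce^{-cn}$.

We use the standard bound $\pr_z(\vartheta>s)\le C(1+x)/\sqrt s$. Apply optional stopping to the martingale $|\mathsf X_s-z|^2-d\sigma^2s$. The probability of moving distance $\sqrt n$ before time $\vartheta\wedge n$ is then at most $C\E[\vartheta\wedge n]/n\le C(1+x)/\sqrt n$. The strong Markov property gives
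\[
 \E_z\bigl[e^{|\mathsf X_{n/3}-z|/\sqrt n};\ \vartheta>n/3\bigr]\le C(1+x)/\sqrt n.
\]
The same bound holds for the reversed walk started at $z'$. Use these two bounds for the first and last thirds of $[0,n]$.

In the middle third, ignore the boundary and discard the event that one of its halves has no jump. The increment over each half then has density at most $Cn^{-d/2}$ and exponential tails on the scale $\sqrt n$. So their sum has density at most $Cn^{-d/2}e^{-|\cdot|/\sqrt n}$. Combining the three parts gives \eqref{eq:killed}.
\end{proof}

On $\Omega_R$, take $V=\bar u$ and use Lemma~\ref{lem:sellke} to return from integrals to sums. For every $y_0$, every $n\in[L_1^2,2L_1^2]$ and $0\le x\le L_0/2$, we get
\begin{equation}\label{eq:upper}
 U(\tau,z)\le C(1+x)\,e^{|z-(0,y_0)|/(4L_1)}\bigl(1+|A^{\psi_*}(t-\gamma n,Y_0)|\bigr).
\end{equation}
In particular, $\bar u$ and $J\bar u$ are at most $\min(1,C\bar A(1+|x|)e^{-x})$ for $x\le(\log L)^2$. Larger $x$ contribute negligibly to the next integral, by \eqref{eq:crude}. Since $\min(1,a)^2\le a^{q'}$, we obtain, for fixed $j$ and $h\ge0$,
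\begin{equation}\label{eq:losstail}
 \int_{|x|\ge h}(1+|x|)^je^x\,\bar uJ\bar u\dd x\le Ce^{-ch}\bar A^{q'}.
\end{equation}
If $f(Y)\ge0$ has supremum and Lipschitz constant at most $L^C$, Lemma~\ref{lem:sellke} then gives, up to a negligible error,
\begin{equation}\label{eq:lossbound}
 \gamma^{-1}\ip{\nu_\tau,(1+|x|)^juf}\le C\int f\bar A^{q'}\dd Y.
\end{equation}

\subsection{Convergence to the wave}
Let $\mathsf C$ be a compact subset of $((0,\sT)\setminus\{s_1,\dots,s_k\})\times\R^m$.

\begin{lem}\label{lem:memory}
For each $\psi$ as in Lemma~\ref{lem:amp},
\[
 \lim_{\delta\downarrow0}\,\limsup_{\ell\to\infty}\,\sup_{\mathsf C}\,\E_R\bigl|A^\psi-I(\psi)\,P_\delta*Z_\ell\bigr|=0.
\]
\end{lem}

\begin{proof}
Use \eqref{eq:duhamel} with $\tau'=\tau_0-s/\gamma$, and average over $s$ with density $\delta^{-1}\omega(s/\delta)$. For small $\delta$ there are no source terms. By Lemma~\ref{lem:amp}\,b) and \eqref{eq:crude}, the average of $w_0\ip{\nu_{\tau'},\Phi^\psi}$ is $I(\psi)P_\delta*Z_\ell+o(1)$, apart from the vertices with $x\notin[0,L]$. By \eqref{eq:occ} and \eqref{eq:bottom}, those vertices contribute $O_\delta(\gamma L^2)=o(1)$ in mean.

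By Lemma~\ref{lem:amp}\,a), \eqref{eq:lossbound} and \eqref{eq:mart}, the other terms have mean absolute value at most
\[
 C\iint_{|t-t_0|\le3\delta}\cK\bigl(\E_R\bar A^{q'}+\E\Upsilon\bigr)+C\Bigl(\int_{|t-t_0|\le3\delta}\cK^q\ip Y^\alpha\dd\mu_\ell\Bigr)^{1/q}+o(1).
\]
The two integrals tend to zero with $\delta$, uniformly in $\ell$, by Lemmas~\ref{lem:tame} and~\ref{lem:amp}\,c).
\end{proof}

\begin{prop}\label{prop:local}
Let $(t_\ell,Y_\ell)\in\mathsf C$, with microscopic coordinates $(\tau_0,y_0)$, and let $A=A_\ell(t_\ell,Y_\ell)$. For every fixed $h$,
\begin{equation}\label{eq:local}
 \sup_{|z-(0,y_0)|\le h}\bigl|\bar u(\tau_0,z)-w(x-\log A)\bigr|\longrightarrow0\quad\text{in probability},
\end{equation}
where $w(+\infty)=0$. Moreover, for $\alpha$ large enough,
\begin{equation}\label{eq:replace}
 \E_R\iint\Bigl|\frac2{w_0\sigma^2}\int xe^x\,\bar uJ\bar u\dd x-A_\ell(\log A_\ell+\fc)\Bigr|\ip Y^{-\alpha}\dd t\dd Y\longrightarrow0.
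\end{equation}
\end{prop}

\begin{proof}
Work on $\Omega_R$ and centre $y$ at $y_0$. For $s\in[1,2]$, put $\tilde U_s(z)=L_1^{-1}U(\tau_0-sL_1^2,L_1z)$. Apply \eqref{eq:upper} from the single time $\tau_0-3L_1^2$. This gives a tight sequence of random variables $K$ with
\begin{equation}\label{eq:dom}
 \tilde U_s(z)\le K(1+x)e^{|z|/4}\qquad\text{for }s\in[1,2]\text{ and }0\le x\le L_0/(2L_1).
\end{equation}
For fixed $\delta$, the functions $P_\delta*Z_\ell$ are locally Lipschitz uniformly in $\ell$, by \eqref{eq:crude}. So Lemmas~\ref{lem:memory} and~\ref{lem:sellke} give, for fixed $s$ and $\psi\in C_c^\infty(\{x>0\})$,
\begin{equation}\label{eq:weakU}
 \int(\tilde U_s-w_0Ax)\psi\dd z\longrightarrow0\quad\text{in probability}.
\end{equation}

We now make this convergence pointwise. Fix $z$ with $x>0$. Let $\psi_0\in C_c^\infty(\{x>0\})$ equal one on the ball of radius $3x/4$ around $z$. On this ball the nonlinear term in \eqref{eq:kendall} is negligible, by \eqref{eq:crude}. Stop the walk $\mathsf X$ when it leaves the ball of radius $x/2$, and use \eqref{eq:dom}. For small $\eps>0$ we get
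\[
 \tilde U_1(z)=\E_0\bigl[(\psi_0\tilde U_{1+\eps})\bigl(z+L_1^{-1}\mathsf X_{\eps L_1^2}\bigr)\bigr]+O(K\eps)+o(1),
\]
where the expectation is over the walk only. The jumps of $\mathsf X$ have a density. By Prokhorov's local limit theorem, $L_1^{-1}\mathsf X_{\eps L_1^2}$ therefore converges in total variation to a centred Gaussian vector. Replace it by that vector, apply \eqref{eq:weakU}, and let $\eps\downarrow0$. This gives $\tilde U_1(z)-w_0Ax\to0$ in probability.

The wave $w(x-\log A)$ solves \eqref{eq:kendall} without error. By \eqref{eq:wtail}, after the same rescaling it has the same limit and obeys a bound like \eqref{eq:dom}. The difference $f=\bar u-w(x-\log A)$ satisfies
\[
 \partial_\tau f=(1-\bar u)Jf-f\,Jw(x-\log A)+O(\ell^{-1/8}).
\]
So Lemma~\ref{lem:compare} applies to $V=|f|$ with $n=L_1^2$, on the likely event $\{A\le L\}$. Its integral term tends to zero in probability, by dominated convergence. The constant $h$ in that lemma is arbitrary, and \eqref{eq:local} follows.

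By \eqref{eq:local}, \eqref{eq:losstail} and \eqref{eq:loss}, the integrand in \eqref{eq:replace} tends to zero in probability at almost every $(t,Y)$. It is at most $C\bar A^{q'}\ip Y^{-\alpha}$. Since $q'<q$, Lemma~\ref{lem:amp}\,c) gives uniform integrability.
\end{proof}

\section{The martingale problem and existence of the flow}\label{sec:mp}

\subsection{An exponential functional}
Fix $\alpha_1$ exceeding $de^{2\sT}$ and all the exponents $\alpha$ above by at least $d$. Let $\cG$ be the cone of functions $c\ip Y^{-\alpha_1}+g_0(Y)$ with $c>0$ and $0\le g_0\in C_c^\infty$. For $g\in\cG$, the derivatives of $\log g$ are bounded, and $g(1+r+|\log g|)^j\le C_jg_R$ for each $j$.

Let $W(s)=-\log\cL(e^s)$. By Lemma~\ref{lem:wave},
\begin{equation}\label{eq:W}
 \kappa W'=J(1-e^{-W}),\qquad W(s)=w_0(\fc-s)e^s+W_1(s),
\end{equation}
where $|W_1|+|W_1'|\le Ce^{(1+2\beta)s}$ for $s$ bounded above. For $g\in\cG$, put $B_g=L+\fc-\log g(Y)$ and $\hat x=x-L+\log g(Y)$, and define
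\[
 F_g=W(\hat x)\,\mathsf s,\qquad \mathsf s=\frac{S_{B_g}(x)}{B_g-x}\Bigl(1+\pi^2\bigl(\fc-\tfrac12\bigr)\frac{x-B_g}{L^2}\Bigr).
\]
Set $F_0=0$. For $g_1,\dots,g_k\in\cG\cup\{0\}$, define
\[
 H_\ell(t)=\exp\Bigl(-\sum_i\ \sum_{v\in\eta_\tau\text{ of colour }i}F_{g_i}(\tau,v)+\sum_{i:\,\tau_i\le\tau}F_{g_i}(\tau_i,o_i)\Bigr).
\]
The last sum includes only those sources that were healthy when switched on. It removes the jumps at the times $\tau_i$, and its terms converge to $-\log\cL(\lambda_ig_i(Y_i))$.

We stop $H_\ell$ when an infected vertex has $x>4L/3$ or $|v|>L^4$. This does not happen on $\Omega_R$. We have $F_g\ge0$ for $0\le x\le3L/2$, and the sum of $|F_g|$ over the vertices with $x<0$ is $O(\gamma)$. Thus $H_\ell\le C$. Finally, define the signed measures
\[
 \mathsf k^i_\ell(t)=\frac{w_0}\gamma\sum_{v\in\eta_\tau}xe^{x-L}u^i(\tau,v)\,\delta_Y.
\]

\begin{lem}\label{lem:drift}
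Let $h_\ell$ be the drift of $H_\ell$, so that $H_\ell(t)-\int_0^th_\ell$ is a martingale. Up to errors that tend to zero in $L^1(\mathrm dt)$ in probability,
\begin{align}
 H_\ell(t)&=\exp\Bigl(-\sum_i\ip{Z^i_\ell(t),g_i}\Bigr)\prod_{s_i\le t}\cL\bigl(\lambda_ig_i(Y_i)\bigr)^{-1},\label{eq:H}\\
 h_\ell(t)&=H_\ell(t)\sum_i\Bigl(\bigl\langle Z^i_\ell(t),\,g_i(\log g_i-\fc)-\tfrac12\Delta g_i\bigr\rangle+\ip{\mathsf k^i_\ell(t),g_i}\Bigr).\label{eq:h}
\end{align}
\end{lem}

\begin{proof}
Work on $\Omega_R$. There $\hat x\le C$ at all infected vertices and their neighbours. Also
\[
 \bigl|F_g-w_0e^{x-L}gS_L\ind_{0\le x\le L}\bigr|\le Ce^{x-L}g_R(1+x_-)^2.
\]
By \eqref{eq:occ} and \eqref{eq:bottom}, the sum of the right side over $\eta_\tau$ has mean $O(1/L)$ after integration in $t$. This proves \eqref{eq:H}.

Write $f_i=1-e^{-F_{g_i}}$. An infection of $v$ with colour $i$ multiplies $H_\ell$ by $1-f_i(v)$. By the symmetry of $J_\ell$,
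\begin{equation}\label{eq:gen}
 \frac{\gamma h_\ell}{H_\ell}=-\sum_i\ \sum_{v\in\eta_\tau\text{ of colour }i}\bigl(\partial_\tau F_{g_i}+J_\ell f_i\bigr)+\sum_i\sum_{v\in\eta_\tau}u^if_i.
\end{equation}
In the second sum, the vertices with $x>(\log L)^2$ are negligible. For the others,
\[
 f_i=w_0e^{x-L}g_i\bigl(x+O(L^{-1}(1+|x|)^4)\bigr).
\]
By \eqref{eq:lossbound}, the second sum gives the terms $\ip{\mathsf k^i_\ell,g_i}$.

For the first sum, drop the index $i$. By \eqref{eq:W}, we have $F_g=w_0e^{x-L}\Phi+\mathsf sW_1(\hat x)$, where
\[
 \Phi=gS_{B_g}(x)\Bigl(1+\pi^2\bigl(\fc-\tfrac12\bigr)\frac{x-B_g}{L^2}\Bigr).
\]
With $\Theta(a)=1-e^{-a}-a$,
\begin{equation}\label{eq:split}
 \partial_\tau F_g+J_\ell f=w_0e^{x-L}\cA\Phi+\Bigl[(\partial_\tau+J_\ell)\bigl(\mathsf sW_1(\hat x)\bigr)+J_\ell\Theta\bigl(\mathsf sW(\hat x)\bigr)\Bigr].
\end{equation}
By \eqref{eq:W}, the bracket would vanish if $\mathsf s=1$, $g$ were constant, $\kappa_L=\kappa$ and $J_\ell=J$. Now $\mathsf s-1$ and its first derivatives are $O(L^{-1}(1+|\hat x|)^2)$, and $\nabla_y\log g=O(L^{-3/2})$. Hence the bracket is at most
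\[
 CL^{-1}e^{(1+\beta)\hat x}\le CL^{-1}e^{x-L}g_Re^{-\beta(B-x)}
\]
in absolute value. By \eqref{eq:occ}, its total contribution has mean $O(1/L)$.

Apply \eqref{eq:taylor} to $\Phi$, with the refined third-order term. Three terms are multiples of $L^{-2}g\cos(\pi x/B_g)$. They come from $\frac12\sigma^2\partial_x^2$, from $\eps_L\partial_x$ and from $\sigma^2\fc\,\partial_x^3$. Their coefficients are $\sigma^2\pi^2$ times $\fc-\frac12$, $\frac12$ and $-\fc+o(1)$, so they cancel. Also $\eps_L-\sigma^2\pi^2/(2B_g^2)=\gamma(\fc-\log g)+O(L^{-4}\log^2L)$. Therefore
\[
 \cA\Phi=\gamma S_L\ind_{0\le x\le L}\bigl(\tfrac12\Delta g+(\fc-\log g)g\bigr)+o(L^{-2})\,g_R(1+x_-)^2.
\]
The error is removed by \eqref{eq:occ} and \eqref{eq:bottom}. Substituting into \eqref{eq:split} and \eqref{eq:gen} gives \eqref{eq:h}.
\end{proof}

\subsection{Subsequential limits}
We now restore the index $\lambda$. All the processes $\eta^\lambda$ use the same edge weights.

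\begin{prop}\label{prop:limit}
Every sequence $\ell\to\infty$ has a subsequence along which the space-time measures $Z^\lambda_\ell$, $\lambda\in\Q^k_{>0}$, converge jointly in law to a max-linear flow. Jointly with this, $A^\lambda_\ell(t_\ell,Y_\ell)$ converges to $Z^\lambda(t,Y)$ whenever $(t_\ell,Y_\ell)\to(t,Y)$ and $t\in(0,\sT)\setminus\{s_1,\dots,s_k\}$.
\end{prop}

\begin{proof}
We treat all non-zero $\lambda\in\Q_{\ge0}^k$ and a countable dense family of test functions at once.

\smallskip\noindent\textbf{Step 1. Compactness.}
By \eqref{eq:crude} and \eqref{eq:lossbound}, the space-time measures $Z_\ell^{\lambda,i}$ and $\mathsf k_\ell^{\lambda,i}$ are tight. Pass to limits $Z^{\lambda,i}$ and $\mathsf k^{\lambda,i}$, and put $Z^\lambda=\sum_iZ^{\lambda,i}$. The function $\ip{Z^\lambda_t,\ip Y^{-\alpha}}$ is almost surely essentially bounded in $t$.

For fixed $\delta$, we have $P_\delta*Z_\ell^\lambda\to P_\delta*Z^\lambda$ locally uniformly. By Lemma~\ref{lem:memory}, $Z^\lambda$ therefore has a density, and $A_\ell^\lambda$ converges to it locally in $L^1$ away from the source times. Likewise $A^\lambda_\ell(t_\ell,Y_\ell)$ converges to the limit in probability of $P_\delta*Z^\lambda(t,Y)$. Lemma~\ref{lem:amp}\,c) gives $\iint(Z^\lambda)^q\ip Y^{-\alpha}<\infty$. By \eqref{eq:lossbound} the $\mathsf k^{\lambda,i}$ have densities, and by \eqref{eq:replace} and Lemma~\ref{lem:sellke},
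\begin{equation}\label{eq:sumk}
 \sum_i\mathsf k^{\lambda,i}=Z^\lambda(\log Z^\lambda+\fc).
\end{equation}

By \eqref{eq:h} and \eqref{eq:lossbound}, the drift $h_\ell$ is the sum of a term that is bounded in probability in $L^{q/q'}(\mathrm dt)$ and a term that tends to zero in $L^1(\mathrm dt)$. So $\int_0^th_\ell$ and $V_\ell(t)=\int_0^t|h_\ell|$ are tight in $C[0,\sT]$. The process
\begin{equation}\label{eq:bounded}
 e^{-V_\ell(t)}H_\ell(t)-\int_0^te^{-V_\ell}\bigl(h_\ell-H_\ell|h_\ell|\bigr)\dd s
\end{equation}
is a martingale bounded by a constant. Uniformly bounded martingales are tight for convergence in Lebesgue measure, and their limits are c\`adl\`ag martingales \cite{MZ}. Along a further subsequence, $H_\ell$ therefore converges in measure. By \eqref{eq:H} and \eqref{eq:crude}, each $\ip{Z^{\lambda,i}_\ell(t),g}$ then converges in $L^1(\mathrm dt)$. Each $Z^{\lambda,i}$ has a c\`adl\`ag version, which we use from now on.

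\smallskip\noindent\textbf{Step 2. A common filtration.}
Let $\lambda$ have positive entries. Enlarge the filtration of $\eta^\lambda$ at time $\tau$ by the weights of all edges with both ends in $\eta^\lambda_\tau$. The residual weights of the boundary edges remain independent exponentials, so \eqref{eq:bounded} remains a martingale. For any other $\lambda'$ there is a constant $C$ with $\eta^{\lambda'}_{\tau-C}\subset\eta^\lambda_\tau$. Thus the enlarged filtration contains the history of $\eta^{\lambda'}$ up to time $\tau-C$. This delay vanishes on the scale $t$.

Hence the limit of \eqref{eq:bounded} is a martingale in the right-continuous filtration $(\cF_t)$ generated by all the limiting processes. Integrate by parts to remove the factor $e^{-V}$. With $H$ the right side of \eqref{eq:H} for the limit, we find that
\begin{equation}\label{eq:mp}
 H(t)-\int_0^tH(s)\sum_i\Bigl(\bigl\langle Z^{\lambda,i}_s,\,g_i(\log g_i-\fc)-\tfrac12\Delta g_i\bigr\rangle+\ip{\mathsf k^{\lambda,i}_s,g_i}\Bigr)\dd s
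\end{equation}
is an $(\cF_t)$-local martingale. If $\lambda$ has a zero entry, the same holds in the filtration of its own limiting processes.

\smallskip\noindent\textbf{Step 3. The heat equation.}
At a source time $s$, \eqref{eq:mp} gives
\[
 \E\Bigl[\exp\Bigl(-\sum_i\ip{Z^{\lambda,i}_s-Z^{\lambda,i}_{s-},g_i}\Bigr)\Bigm|\cF_{s-}\Bigr]=\prod_{i:s_i=s}\cL\bigl(\lambda_ig_i(Y_i)\bigr).
\]
So each colour $i$ with $s_i=s$ starts from $\lambda_iD_i^\lambda\delta_{Y_i}$, and the other colours do not jump. The $D_i^\lambda$ are independent copies of $D$, independent of $\cF_{s-}$.

Between source times we use the identity
\begin{equation}\label{eq:lk}
 a\log a=(1-\gE)a+\int_0^\infty\bigl(e^{-a\upsilon}-1+a\upsilon\ind_{\upsilon\le1}\bigr)\upsilon^{-2}\dd\upsilon.
\end{equation}
Take the $g_i$ to be linear combinations of finitely many elements of $\cG$. After localization, \eqref{eq:mp} extends analytically to coefficients with positive real part, and by continuity to imaginary coefficients. These exponential local martingales determine the semimartingale characteristics \cite[Theorem II.2.42]{JS}. The only terms in \eqref{eq:mp} that are not linear in the test functions are the $\ip{Z^{\lambda,i},g_i\log g_i}$, one for each colour. By \eqref{eq:lk}, there is no continuous martingale part, and \emph{only one colour jumps at a time}. Colour $i$ jumps by $a\delta_Y$ with intensity $Z^{\lambda,i}(t,Y)\,a^{-2}\dd t\dd Y\dd a$.

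Choose a predictable version of the density $Z^\lambda$. For each jump $a\delta_Y$, place an atom at $(t,Y,a/Z^\lambda(t,Y))$. On the set $\{Z^\lambda=0\}$, add the atoms of an independent Cauchy noise. The resulting point process $\xi^\lambda$ has compensator $\upsilon^{-2}\dd t\dd Y\dd\upsilon$. It is therefore Poisson relative to the filtration \cite[Theorem II.4.8]{JS}. When all $g_i$ equal $g$, \eqref{eq:sumk} turns the sum in \eqref{eq:mp} into
\[
 -\ip{Z^\lambda,\tfrac12\Delta g}+\int Z^\lambda g\log(Z^\lambda g)\dd Y.
\]
By \eqref{eq:lk}, the canonical decomposition of $\ip{Z^\lambda,g}$ is then \eqref{eq:weak}, with $a_i=\lambda_iD_i^\lambda$. Proposition~\ref{prop:she}\,c) gives $Z^\lambda=\sum_i\lambda_iD_i^\lambda\cZ^{\xi^\lambda}(s_i,Y_i;\cdot)$. Part b) identifies the limit of $A^\lambda_\ell(t_\ell,Y_\ell)$.

\smallskip\noindent\textbf{Step 4. Max-linearity.}
Multiplying $\lambda$ by $c$ shifts time by $\kappa_L^{-1}\log c$ and heights by $\log c$. The weight $S_L\ind_{[0,L]}$ is $1$-Lipschitz, so \eqref{eq:occ} gives $Z^{c\lambda}=cZ^\lambda$. The cluster $\eta^\lambda$ increases with $\lambda$, and its vertices of colour $i$ belong to $\eta^{\lambda_ie_i}$, where $e_i$ is the $i$th unit vector. By right-continuity, at all times,
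\begin{equation}\label{eq:order}
 Z^{\lambda,i}_t\le\lambda_iZ^{e_i}_t\le Z^\lambda_t,\qquad (\min_i\lambda_i)Z^{\mathbf 1}_t\le Z^\lambda_t\le|\lambda|Z^{\mathbf 1}_t,
\end{equation}
where $\mathbf 1=(1,\dots,1)$. At time $s_i$, the first inequality gives $D_i^\lambda\le D_i:=D_i^{e_i}$. Both sides have the same law, so they are equal.

Suppose that some $Z^{\lambda'}$ with $\lambda'\in\Q^k_{>0}$ jumps at $(t,Y)$, where $t$ is not a source time. The compensator of the jumps is diffuse in $Y$, while the set of atoms of $Z^{\mathbf 1}_{t-}$ is countable and predictable. So $Z^{\mathbf 1}_{t-}(\{Y\})=0$. By \eqref{eq:order}, every $Z^\lambda$ with $\lambda\in\Q^k_{>0}$ jumps at $(t,Y)$, by the amount $Z^\lambda_t(\{Y\})$.

Put $\theta_i=Z^{e_i}_t(\{Y\})$. By \eqref{eq:order}, this jump is at least $\max_i\lambda_i\theta_i$. By Step 3 it is carried by a single colour $i$, so it is at most $\lambda_i\theta_i$ for that $i$. This proves \eqref{eq:maxlin}.
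\end{proof}

\section{Self-duality: proof of Theorem~\ref{thm:flow}}\label{sec:dual}

Every finite list of points is a limit of positions of distinct vertices. So existence follows from Proposition~\ref{prop:limit}. To prove uniqueness, let $(Z^\lambda)$ be any max-linear flow.

\subsection{The spectral measure}
Record the jumps \eqref{eq:maxlin} as points $(t,Y,\theta)$. By \eqref{eq:weak}, their compensator has the form $\mathrm dt\dd Y\,\mu_{t,Y}(\mathrm d\theta)$, with
\[
 \mu_{t,Y}\{\theta:|\lambda\theta|>a\}=Z^\lambda(t,Y)/a\qquad\text{for all positive rational }\lambda\text{ and }a.
\]
The complements of these sets are rectangles, so these values determine $\mu_{t,Y}$. They also show that $\mu_{t,Y}$ is homogeneous of degree $-1$. In polar coordinates it is therefore $\upsilon^{-2}\dd\upsilon\,M_t(Y,\mathrm d\theta)$, for a measure $M_t(Y,\cdot)$ on $\{\theta\ge0:|\theta|=1\}$, and
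\begin{equation}\label{eq:spectral}
 Z^\lambda(t,Y)=\int|\lambda\theta|\,M_t(Y,\mathrm d\theta).
\end{equation}
We use \eqref{eq:spectral} to define $Z^\lambda$ for all $\lambda\in(0,\infty)^k$.

The integrals \eqref{eq:spectral} determine the measure, and by compactness it depends continuously on them. By Proposition~\ref{prop:she}\,b), we may thus take $M_t(Y,\cdot)$ continuous in probability away from the source times. The measure $M_t=M_t(Y,\mathrm d\theta)\dd Y$ has a c\`adl\`ag version. At time $s_i$ it gains the atom $D_i\delta_{(Y_i,e_i)}$.

Consider a finite sum $F(Y,\theta)=\sum_lg_l(Y)|\lambda^l\theta|$ with $0\le g_l\in C_b^2$. In \eqref{eq:weak} for $Z^\lambda$, the jump $\upsilon\theta$ is compensated when $\upsilon|\lambda\theta|\le Z^\lambda(t,Y)$. So It\^o's formula and \eqref{eq:lk} show that, between source times, $e^{-\ip{M_t,F}}$ has drift $e^{-\ip{M_t,F}}$ times
\begin{equation}\label{eq:jointgen}
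 -\ip{M_t,\tfrac12\Delta F}+\sum_l\int g_l(Y)|\lambda^l\theta|\,\log\frac{F(Y,\theta)\,Z^{\lambda^l}(t,Y)}{|\lambda^l\theta|}\,M_t(\mathrm dY,\mathrm d\theta).
\end{equation}
By approximation with finite sums, the same formula holds for the mixtures used below, in which $\lambda^l$ ranges over a compact subset of $(0,\infty)^k$.

\subsection{The duality relation}
Take points $(t_j,Y'_j)$, $1\le j\le k'$, with $t_j\in(0,\sT)\setminus\{s_1,\dots,s_k\}$. Take an independent max-linear flow with sources $(\sT-t_j,Y'_j)$, and read it backwards in time. Denote its fields by $Z'$ and its spectral measure by $M'$.

\begin{prop}\label{prop:dual}
For every positive rational matrix $(\lambda_{ij})$,
\begin{equation}\label{eq:dual}
 \E\prod_j\cL\bigl(Z^{\lambda_{\cdot j}}(t_j,Y'_j)\bigr)=\E\prod_i\cL\bigl(Z'^{\,\lambda_{i\cdot}}(s_i,Y_i)\bigr).
\end{equation}
\end{prop}

\begin{proof}
Let $\Gamma(\theta,\theta')=\max_{i,j}\theta_i\lambda_{ij}\theta'_j$. It is bounded above and below on the two unit spheres. Let $\varrho=\varrho_\eps$ be the probability density on $\R^m$ proportional to $e^{-\ip{Y/\eps}}$. Put
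\begin{gather*}
 G(Y,\theta')=\int\Gamma\,M_t(Y,\mathrm d\theta),\qquad G'(Y',\theta)=\int\Gamma\,M'_{t'}(Y',\mathrm d\theta'),\\
 \pi_{t,t'}=\varrho(Y-Y')\,\Gamma(\theta,\theta')\,M_t(\mathrm dY,\mathrm d\theta)\,M'_{t'}(\mathrm dY',\mathrm d\theta'),
\end{gather*}
and let $\Pi(t,t')$ be the total mass of $\pi_{t,t'}$. Write $Z=Z^{\mathbf 1}$ and $Z'=Z'^{\,\mathbf 1}$, so that $G\asymp Z$ and $G'\asymp Z'$.

The times $s_i$ and $t_j$ cut $(0,\sT)$ into open intervals. For $t,t'$ in one such interval $I$, define
\[
 f(t,t')=\E\bigl[\Xi\,e^{-\Pi(t,t')}\bigr],\qquad
 \Xi=\prod_{t_j\le\inf I}\cL\bigl(Z^{\lambda_{\cdot j}}(t_j,Y'_j)\bigr)\prod_{s_i\ge\sup I}\cL\bigl(Z'^{\,\lambda_{i\cdot}}(s_i,Y_i)\bigr).
\]
On the first interval $f(t,t)$ equals the right side of \eqref{eq:dual}, and on the last interval it equals the left side. We show that its total change tends to zero with $\eps$.

\smallskip\noindent\textbf{Step 1. Logarithmic moments.}
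Let $\mathsf E_n$ be the event that $\vartheta_n>\sT$ for the noises of $Z$ and $Z'$, and that the source variables of both flows are at most $n$. By \eqref{eq:w}, we have $\pr(\mathsf E_n^c)\le Cn^{-1}\log n$. Suppose that $V\ge0$ and $\E[V;\mathsf E_n]\le Ke^{C\sqrt n}$ for all $n$, where $K\ge1$. Taking $n\approx ca^2$ gives $\pr(\log V>a+\log K)\le Ca^{-2}\log a$ for large $a$. Hence
\begin{equation}\label{eq:logmoment}
 \|\log^+V\|_{L^{3/2}}\le C(1+\log K).
\end{equation}
We also use the following consequence of Jensen's inequality. For a measure $\pi$ of mass $\Pi$, a function $h\ge0$ and a constant $a>0$,
\begin{equation}\label{eq:jensen}
 e^{-\Pi}\int\log^+h\dd\pi\le C_a\Bigl(1+\log^+\int h^a\dd\pi\Bigr).
\end{equation}

\smallskip\noindent\textbf{Step 2. The two derivatives.}
Condition on the backward flow, and apply \eqref{eq:jointgen} with $F=\varrho*G'$. The drift of $e^{-\Pi}$ in $t$ is $e^{-\Pi}\Psi$, where
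\[
 \Psi=\int\Bigl(-\frac{\Delta\varrho}{2\varrho}(Y-Y')+\log\frac{(\varrho*G')(Y,\theta)\,G(Y,\theta')}{\Gamma(\theta,\theta')}\Bigr)\dd\pi_{t,t'}.
\]
The ratio $\Delta\varrho/\varrho$ is bounded. The argument of the logarithm is comparable to $h(Y)=Z(t,Y)\,(\varrho*Z')(t',Y)$, and so is the density of the $Y$-marginal of $\pi_{t,t'}$. By \eqref{eq:jensen},
\[
 e^{-\Pi}|\Psi|\le C_\eps+C\log^+\int(h^q+h^{1/2})\dd Y.
\]
By independence, \eqref{eq:shemoment} and \eqref{eq:logmoment}, the right side is bounded in $L^{3/2}$ on compact subsets of $I^2$. So the local martingale is a true martingale, and $\partial_tf=\E[\Xi e^{-\Pi}\Psi]$. This derivative is continuous on $I^2$, by continuity in probability of the spectral measures and the same moment bounds.

By symmetry, $\partial_{t'}f=-\E[\Xi e^{-\Pi}\Psi']$, where $\Psi'$ has $(\varrho*G)(Y',\theta')\,G'(Y',\theta)$ in the numerator. In $\Psi-\Psi'$, the terms containing $\Delta\varrho$ and $\log\Gamma$ cancel. Define the Jensen gap
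\[
 \cJ(G)=\varrho*(G\log G)-(\varrho*G)\log(\varrho*G)\ge0.
\]
We obtain
\begin{equation}\label{eq:derivative}
 \frac{\mathrm d}{\mathrm dt}f(t,t)=\E\Bigl[\Xi\,e^{-\Pi}\Bigl(\int\cJ(G)\dd M'_t-\int\cJ(G')\dd M_t\Bigr)\Bigr].
\end{equation}

\smallskip\noindent\textbf{Step 3. Removing the mollifier.}
By symmetry it is enough to treat the second integral. Let $a=1-1/q$. H\"older's inequality gives
\[
 a\,\cJ(G')\le\frac{\varrho*G'^{\,1+a}}{(\varrho*G')^a}\le C\,(\varrho*Z'^{\,q})^{1/q}.
\]
Fix $t\in I$. The function $\log(G'/Z')$ is Lipschitz in $\theta$, uniformly in $Y$. So Lebesgue's differentiation theorem shows that, for almost every $Y$, we have $\cJ(G')(Y,\theta)\to0$ for all $\theta$ as $\eps\downarrow0$. By independence and \eqref{eq:shemoment}, the $q$th moment of $Z\,(\varrho*Z'^{\,q})^{1/q}$ on $\mathsf E_n$ is at most $C_{n,t}e^{-|Y|}$, uniformly in $\eps$. Hence $\int\cJ(G')\dd M_t\to0$ in probability.

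Next apply \eqref{eq:jensen} with $h=G'(Y',\theta)/(\varrho*G')(Y,\theta)$. It gives
\[
 e^{-\Pi}\int\cJ(G')\dd M_t\le C+C\log^+\int Z\,(\varrho*Z'^{\,q})^{1/q}\dd Y.
\]
By \eqref{eq:shemoment}, the bound \eqref{eq:logmoment} applies to the last integral with $K=C\operatorname{dist}(t,\partial I)^{-C}$, uniformly in $\eps$. So the left side is bounded in $L^{3/2}(\pr\otimes\mathrm dt)$. It follows that the integral of \eqref{eq:derivative} over $I$ tends to zero.

\smallskip\noindent\textbf{Step 4. The cut points.}
When $t$ passes $s_i$, the factor $\cL(Z'^{\,\lambda_{i\cdot}}(s_i,Y_i))$ leaves $\Xi$, and $\Pi$ increases by $D_i\,(\varrho*Z'^{\,\lambda_{i\cdot}})(s_i,Y_i)$. The variable $D_i$ is independent of $\cF_{s_i-}$ and of the backward flow. Averaging over it restores the lost factor, with $\varrho*Z'^{\,\lambda_{i\cdot}}$ in place of $Z'^{\,\lambda_{i\cdot}}$. By Proposition~\ref{prop:she}\,a) and b), the difference tends to zero with $\eps$. The times $t_j$ are treated symmetrically.
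\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:flow}]
Fix one backward flow. By \eqref{eq:dual}, the left side of that identity is the same for every max-linear flow with the given sources. Points and columns may be repeated. So all joint moments of the bounded variables $\cL(Z^{\lambda}(t,Y))$, with $t$ not a source time, are determined. Since $\cL$ is injective, so is the joint law of the fields.
\end{proof}

\section{Passage times: proof of Theorem~\ref{thm:main}}\label{sec:end}

In Section~\ref{ssec:growth}, take the deleted vertices to be the targets. Let $X^\circ_{ij}\le X(o_i,v_j)$ be the centred passage time along paths that avoid all targets other than $v_j$. Let $\tau'_j$ be the time at which $v_j$ has height $0$. Its coordinates $(t,Y)$ at that time tend to $(t_j,Y_j')$.

The event $\{X^\circ_{ij}<-\log\lambda_{ij}\text{ for all }i\}$ says that the cluster $\eta^{\lambda_{\cdot j}}$ has crossed no edge to $v_j$ by time $\tau_j'$. Condition on the weights of the edges that do not touch a target. These events are then independent in $j$, with probabilities $\exp(-\Lambda^{\lambda_{\cdot j}}(\tau'_j,v_j))$. Therefore
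\[
 \pr\bigl(X^\circ_{ij}<-\log\lambda_{ij}\text{ for all }i,j\bigr)=\E\prod_j\bigl(1-\bar u^{\lambda_{\cdot j}}(\tau'_j,v_j)\bigr).
\]
Recall that $1-w(-\log A)=\cL(A)$. By \eqref{eq:local} and Proposition~\ref{prop:limit}, every subsequential limit of this probability equals the right side of \eqref{eq:main} for some max-linear flow. By Theorem~\ref{thm:flow}, the whole sequence converges. This proves \eqref{eq:main} for $X^\circ$.

Now fix $i,j$ with $s_i<t_j$, and repeat the argument with the single source $o_i$. Do this once with all the targets deleted and once with only $v_j$ deleted. For one source, \eqref{eq:spectral} gives $Z^\lambda=\lambda Z^1$. So the distribution functions of $X^\circ_{ij}$ and of $X(o_i,v_j)$ both converge to
\begin{equation}\label{eq:marginal}
 a\longmapsto\E\,\cL\bigl(e^{-a}D\,\cZ^\xi(s_i,Y_i;t_j,Y'_j)\bigr).
\end{equation}
By Proposition~\ref{prop:she}\,a), this is the distribution function of a real random variable. Since the two variables are ordered and have the same limit law, their difference tends to zero in probability. If $s_i>t_j$, then $X(o_i,v_j)\le L+b\cdot(v_j-o_i)\to-\infty$. The marginals \eqref{eq:marginal} are continuous, so \eqref{eq:main} passes from $X^\circ$ to $X$. The array $(X(o_i,v_j):s_i<t_j)$ is tight, and its distribution function converges on a dense set. Hence it converges in law. \qed

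\begin{proof}[Proof of Corollary~\ref{cor:one}]
Translate the vertices so that the source has a positive time. Then use \eqref{eq:main}, the identity $Z^\lambda=\lambda Z^1$, and $\cL(e^{-a}A)=\pr(\log A+\log D+G<a)$ for an independent standard Gumbel variable $G$.
\end{proof}

\section{Discussion and open problems}\label{sec:open}

\begin{enumerate}[\upshape 1.]
\item \textbf{Longer distances.}
Our results concern distances of order $(\log\ell)^3$ in $\V$. They do not give the fluctuation exponents for fixed $\ell$. For $d=2$, it is natural to expect that the limit metric converges to the directed landscape \cite{DOV} at large times, under KPZ scaling.

\item \textbf{Other weights.}
We treated only exponential weights, and used them for the Markov property and in Lemma~\ref{lem:sellke}. We expect the same flow for the Weibull weights of \cite{DK}, with a different law of $D$.

\item \textbf{A direct construction.}
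We obtained the max-linear flow as a limit. It would be useful to construct all the noises $\xi^\lambda$ from one Poisson process, and to describe the geodesics of the limit metric in those terms.
\end{enumerate}

\end{document}
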